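\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Optimal Approximation for Batched Near Neighbor Search\\ in Every Symmetric Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that under any symmetric norm on $\R^d$, a batch of $n$ near neighbor queries against $n$ points can be answered with approximation $3+\e$ in time $n^{15/8+o(1)}$, provided that $\log d=o(\log n/\log\log n)$. The closest pair can be approximated within $2+\e$ in the same time. The exponent depends neither on the norm nor on $\e$. Under the Strong Exponential Time Hypothesis, no truly subquadratic algorithm achieves a factor below $3$, respectively $2$, for all symmetric norms. The best published approximation for this class is $(\log\log n)^{O(1)}$, and metric expansion shows that data structures with polynomial space and a constant number of probes cannot achieve any constant factor.

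We also give a composition theorem. It yields a constant approximation in truly subquadratic time for every product of constant depth built from symmetric norms, in any dimension $n^{o(1)}$.
\end{abstract}

\section{Introduction}

In the Near Neighbor Problem we are given a set $P$ of $n$ points in a metric space and a radius $r$. For a query $q$ that has a point of $P$ within distance $r$, we must find a point of $P$ within distance $cr$. A central question is which approximation $c$ a given space allows if we insist on beating exhaustive search by a polynomial factor.

For $\ell_1$ and $\ell_2$ every constant $c>1$ is possible. Beyond these spaces the known factors grow. Indyk~\cite{Ind01} obtained $O(\log\log d)$ for $\ell_\infty^d$. Andoni, Nguyen, Nikolov, Razenshteyn and Waingarten~\cite{ANNRW17} obtained $(\log\log n)^{O(1)}$ for all symmetric norms. This class contains the $\ell_p$, Orlicz, Lorentz and top-$k$ norms.

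Panigrahy, Talwar and Wieder~\cite{PTW10} traced such growth to the expansion of the metric. Their framework recovers the bound of Andoni, Croitoru and P\u{a}tra\c{s}cu~\cite{ACP08}: in $\ell_\infty^d$, a deterministic data structure with polynomial space and a constant number of probes has approximation $\Omega(\log\log d)$. Conditional lower bounds, which apply to all algorithms, stop much earlier. They reach the factor $3$, where the triangle inequality blocks the known reductions~\cite{Rub18}.

We close this gap for symmetric norms when the queries are given in a batch. The growth disappears, and the right factor is $3$.

\subsection{Basic Definitions}

Let $P$ (the data) and $Q$ (the queries) be sets of at most $n$ points each. A pair $(q,p)\in Q\times P$ is \emph{near} if its distance is at most $r$. In \emph{batched $c$-ANNS} we must output, for every query that belongs to a near pair, a data point within distance $cr$ of it. In the \emph{$c$-closest pair} problem there is a single set. If two of its points are within distance $r$, we must output two of its points within distance $cr$. The optimization versions follow by trying the radii $(1+\e)^i$ over the range of distances.

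\begin{definition}[Symmetric norm]
A norm on $\R^d$ is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates.
\end{definition}

\begin{definition}[Symmetric product]
A \emph{symmetric product} of metric spaces $M_1,\dots,M_d$ is the set $M_1\times\dots\times M_d$ with the distance $\|(a_1\dist_1(x_1,y_1),\dots,a_d\dist_d(x_d,y_d))\|$, where the norm is symmetric and the $a_j$ are positive. The real line has \emph{depth} $0$. A symmetric product of spaces of depth at most $h-1$ has depth at most $h$.
\end{definition}

\subsection{Our Contributions}

Throughout, $\e\in(0,1]$ is fixed, and hidden constants may depend on it. The algorithms are randomized and succeed with probability $1-O(1/n)$.

\subsubsection{Symmetric Norms}

\begin{theorem}\label{thm:main}
For every symmetric norm on $\R^d$ with $d\le n$, batched $(3+\e)$-ANNS and $(2+\e)$-closest pair can be solved in time
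\[
n^{15/8+o(1)}\cdot d^{O(\log\log n)}.
\]
This is $n^{15/8+o(1)}$ whenever $\log d=o(\log n/\log\log n)$.
\end{theorem}

Both factors are best possible for the class. Under the Strong Exponential Time Hypothesis (SETH), in $\ell_\infty^d$ with $d=\omega(\log n)$, time $n^{2-\Omega(1)}$ does not suffice for batched $c$-ANNS with a constant $c<3$ (\cite{Ind01}; see \cite[Lemma 3.7]{KS20}). It also does not suffice for $c$-closest pair with a constant $c<2$~\cite{DKL18}.

Smaller batches also benefit. For $n^\beta$ queries, with $0<\beta\le1$ fixed, we split the data into groups of size $n^\beta$. In the same range of dimensions this gives time $n^{1-\beta/8+o(1)}$ per query.

The proof also covers norms without permutation symmetry, if they are a maximum of few weighted $\ell_1$ norms.

\begin{theorem}\label{thm:facets}
Consider a norm $\|v\|=\max_{a\le K}\sum_j\omega_{aj}|v_j|$ with given weights $\omega_{aj}\ge0$. If $\log(K\log n)\cdot\log(d\log n)=o(\log n)$, then batched $(3+\e)$-ANNS and $(2+\e)$-closest pair can be solved in time $n^{15/8+o(1)}$.
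\end{theorem}

\subsubsection{Product Spaces}

At the price of a larger constant, we can handle all dimensions $n^{o(1)}$ and nest the norms.

\begin{theorem}\label{thm:products}
For every $h$ there are constants $C$ and $\alpha>0$ such that the following holds. In every space of depth at most $h$ in which each product has $n^{o(1)}$ factors, batched $C$-ANNS and $C$-closest pair can be solved in time $O(n^{2-\alpha})$.
\end{theorem}

\paragraph{What is not proved.} These are results for batches. They give no data structure for a single query, and they do not decide the cell probe conjectures of~\cite{PTW10}. They also do not cover arbitrary norms.

\subsection{Related Work}

Kapralov and Panigrahy~\cite{KP12} extended the expansion bound for $\ell_\infty$ to randomized data structures. For $\ell_p$ with $p>2$, the published approximations grow either with $p$~\cite{ANNRW18,KrP26} or with $d$~\cite{And09}. The product constructions of Indyk~\cite{Ind02} and of Andoni, Indyk and Krauthgamer~\cite{AIK09} lose a factor $\log\log n$ at each level. All these works build data structures, which is the harder task. We know of no better published approximation for batches.

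Valiant~\cite{Val15} and Alman, Chan and Williams~\cite{ACW16} used fast matrix multiplication for batches in Hamming and Euclidean space. Like them, we sum a matrix of low rank over groups of points. Their matrices are fixed polynomials, while ours is fitted to the input. We read off a large summand by bit tests, as in Pagh~\cite{Pag13}.

\paragraph{Comparison to~\cite{ANNRW17}:}
Reducing a symmetric norm to top-$k$ norms through a net of rounded vectors is the idea of that paper, which builds on~\cite{BBCKY17}. Lemma~\ref{lem:profiles} is a variant of it. That paper takes a maximum over the whole net, whereas we guess one element. This leaves only $O(\log d)$ constraints, and Section~\ref{sec:walls} handles them together with a loss of only $1+\e$.

\paragraph{Other ideas we use:}
The identity $H+H^{T}=\one\one^T$ is the standard tool for the rank of tournament matrices~\cite{dC91}. Lemma~\ref{lem:equalizer} combines it with a leave-one-out argument of the kind used for linear regression~\cite{FW02}. The exponential scaling in Lemma~\ref{lem:sum} is due to Andoni~\cite{And09}.

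\subsection{Notation and Preliminaries}

We count arithmetic operations, roundings, random samples and evaluations of the given norms. We assume that $n$ is larger than a suitable constant, and we allow distinct points to be at distance zero. Symmetric norms are scaled so that $\|(1,0,\dots,0)\|=1$. Hence $\|v\|_\infty\le\|v\|\le\|v\|_1$. We write $x^+=\max(x,0)$, and $\tp_k(v)$ for the sum of the $k$ largest numbers $|v_j|$. For every $\theta\ge0$,
\begin{equation}\label{eq:hinge}
\tp_k(v)\le k\theta+\sum_j(|v_j|-\theta)^+ .
\end{equation}

We use three known facts.
\begin{itemize}
\item \emph{Majorization}~\cite{MOA11}. If $\tp_k(v)\le\tp_k(e)$ for all $k$, then $\|v\|\le\|e\|$ in every symmetric norm.
\item \emph{Rectangular multiplication}~\cite{Cop97}. An $N\times N^{0.29}$ matrix and an $N^{0.29}\times N$ matrix can be multiplied in $N^{2+o(1)}$ operations.
\item \emph{Chernoff bounds.} Let $X$ be a sum of independent variables in $[0,1]$, and let $t>0$. If $\Ex X\le M$, then $\Pr[X\ge M+t]\le e^{-t^2/(2M+t)}$. If $\Ex X\ge M>0$, then $\Pr[X\le M-t]\le e^{-t^2/(2M)}$.
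\end{itemize}

All our algorithms go through the following intermediate problem.

\begin{definition}[Listing]
Let $\kappa\ge2$ and $0<\gamma\le1/2$. A query is \emph{$(\kappa,\gamma)$-sparse} if at most $n^{1-\gamma}$ queries lie within distance $\kappa r$ of it. A \emph{$(\kappa,\gamma)$-listing algorithm} outputs a list of pairs. Any fixed near pair whose query is $(\kappa,\gamma)$-sparse must be in the list with probability at least $1/2$.
\end{definition}

The list may contain other pairs too. In Section~\ref{sec:applications} we show that $(\kappa,\gamma)$-listing gives the factor $\kappa+1$ for ANNS and the factor $\kappa$ for closest pair.

\subsection{Overview of Techniques}

Suppose that the balls of radius $r$ around the queries are disjoint, and that every two of them are separated by a simple function. A data point $p$ then defines a tournament on the queries: of two queries, the winner is the one on whose side $p$ lies. If $p$ is near $q$, then $q$ wins every game.

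Sample a few queries as landmarks. We show that in \emph{any} tournament the landmarks can be given real weights so that, for most players, the total weight of the landmarks they lose to is close to $1$. For a player who never loses, this total is $0$. Subtracting from $1$ gives a matrix that is $1$ on near pairs and small on average. If the separating functions come from a small family, the matrix has low rank, and its large entries can be found by matrix multiplication.

The weights have both signs, so the argument needs separators that are \emph{exactly} right on the near pair. Linear functionals do not do this, and the balls of a general symmetric norm are not separated by single coordinates. We proceed in two steps.

\medskip\noindent{\em Profiles:} We guess the rounded shape of the vector $p-q$. This replaces the norm by $O(\log d)$ constraints, each of which is a sum over the coordinates.

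\medskip\noindent{\em Wall Sampling:} For each constraint we place random axis-parallel walls. The density is chosen so that at most $\mu=O(\log\log n)$ walls put $p$ on the wrong side of $q$, while at least $2\mu+1$ walls separate $q$ from a distant query. The majority vote of $2\mu+1$ separating walls is then exact. The bound on wrong walls is a single event about the pair $(q,p)$, and it serves for all the other queries at once. This is why $\mu$ can be $O(\log\log n)$ and not $\Theta(\log n)$. The number of possible votes is then only $n^{o(1)}d^{O(\log\log n)}$.

\section{Listing from Comparisons}\label{sec:core}

\subsection{Preliminaries}

\begin{definition}[Comparison system]
A \emph{comparison system} of size $D$ is a set $\cH$ of $D$ functions $P\to\{0,\frac12,1\}$, together with a choice of $h_{qq'}\in\cH$ for all $q,q'\in Q$ such that
\[
h_{qq'}(p)+h_{q'q}(p)=1\qquad\text{for all }p\in P .
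\]
Its \emph{cost} $\tau\ge1$ bounds the time needed to find the index of $h_{qq'}$ in $\cH$, and the time needed to evaluate a function of $\cH$. A query $q'$ is an \emph{obstacle} for the pair $(q,p)$ if $h_{qq'}(p)\ne0$.
\end{definition}

We read $h_{qq'}(p)=1$ as ``$q$ loses to $q'$ at $p$''. Note that $h_{qq}=\frac12$.

\subsection{Main Result}

\begin{theorem}\label{thm:core}
Given a comparison system of size $D$ and cost $\tau$, and an integer $1\le\lambda\le n^{1/8}$, one can output a list of pairs in time $\tau Dn^{2+o(1)}/\lambda$ such that the following holds. Any fixed pair with at most $n/(10\lambda^3)$ obstacles is in the list with probability at least $4/5$.
\end{theorem}

We first construct the weights and then prove the theorem.

\subsection{Equalizing a Tournament}

\begin{lemma}\label{lem:equalizer}
Let $h:Q\times Q\to[0,1]$ satisfy $h(q,q')+h(q',q)=1$ for all $q,q'$. Let $\lambda\ge1$ be an integer and let $R=\lambda^2$. Draw $c_1,\dots,c_R$ independently and uniformly from $Q$, and let $H_{ab}=h(c_a,c_b)$. Then $A=H+\lambda I$ is invertible, and $w=A^{-1}\one$ satisfies
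\[
\Ex\ \frac1{|Q|}\sum_{q\in Q}\Big(1-\sum_{b=1}^R h(q,c_b)w_b\Big)^2\le\frac4\lambda .
\]
\end{lemma}

\begin{proof}
Consider a square matrix $H$ of any order with $H+H^T=\one\one^T$. For every $x$,
\begin{equation}\label{eq:form}
x^T(H+\lambda I)x=\tfrac12(\one^Tx)^2+\lambda\|x\|_2^2 .
\end{equation}
So $H+\lambda I$ is invertible, and its inverse has operator norm at most $1/\lambda$. If $(H+\lambda I)x=\one$, the left side of \eqref{eq:form} equals $\one^Tx$. Therefore
\begin{equation}\label{eq:small}
\lambda\|x\|_2^2=\one^Tx-\tfrac12(\one^Tx)^2\le\tfrac12 .
\end{equation}

Draw one more independent uniform query $c_0$. Let $u_b=h(c_0,c_b)$ and $v_a=h(c_a,c_0)$ for $a,b\in[R]$. The quantity to be bounded is $\Ex(1-u^Tw)^2$. Let $(x_0,y)$ solve the system for all $R+1$ samples:
\[
(\lambda+\tfrac12)x_0+u^Ty=1,\qquad x_0v+Ay=\one .
\]
The second equation gives $y=w-x_0A^{-1}v$. Substituting into the first,
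\[
1-u^Tw=x_0\big(\lambda+\tfrac12-u^TA^{-1}v\big).
\]
We have $|u^TA^{-1}v|\le R/\lambda=\lambda$, so $|1-u^Tw|\le\frac52\lambda|x_0|$.

The $R+1$ samples are exchangeable, and hence so are the coordinates of $(x_0,y)$. By \eqref{eq:small}, $\Ex x_0^2\le 1/(2\lambda(R+1))\le1/(2\lambda^3)$. We conclude that $\Ex(1-u^Tw)^2\le 25/(8\lambda)$.
\end{proof}

\subsection{Finding the Large Entries}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
If $|Q|\le n/\lambda$ we output all pairs. Otherwise we draw $R=\lambda^2$ independent uniform landmarks $c_1,\dots,c_R\in Q$. For each $p\in P$ we compute the weights $w(p)$ of Lemma~\ref{lem:equalizer} for the tournament $h(q,q')=h_{qq'}(p)$. Define
\[
F(q,p)=1-\sum_{b=1}^R h_{qc_b}(p)\,w_b(p).
\]

Number the queries with $L=\lceil\log_2(n+1)\rceil$ bits. Independently, give each query a uniform sign $\sigma(q)\in\{\pm1\}$ and put it in a uniform one of $B=\lceil360nL/\lambda\rceil$ buckets. For each bucket $\beta$ and bit position $i$, let $Q_{\beta i}$ be the set of queries in $\beta$ whose $i$th bit is $1$. We compute all the sums
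\[
S(\beta,i,p)=\sum_{q\in Q_{\beta i}}\sigma(q)F(q,p).
\]
For each $(\beta,p)$ we form the number whose $i$th bit is $1$ exactly when $|S(\beta,i,p)|>1/2$. If it is the number of a query $q$, we output $(q,p)$.

\medskip\noindent{\em Correctness:} Fix a pair $(q,p)$ with at most $n/(10\lambda^3)$ obstacles. The probability that some landmark is an obstacle is at most $R\cdot\frac{n}{10\lambda^3}\cdot\frac{\lambda}{n}=\frac1{10}$. If no landmark is an obstacle, then $F(q,p)=1$.

Let $\beta$ be the bucket of $q$, and let $Z_i$ be the contribution of the queries other than $q$ to $S(\beta,i,p)$. The signs are independent, so Lemma~\ref{lem:equalizer} gives
\[
\Ex Z_i^2\le\frac1B\,\Ex\sum_{q'\in Q}F(q',p)^2\le\frac{4n}{\lambda B}.
\]
The probability that $|Z_i|\ge1/3$ for some $i$ is thus at most $36nL/(\lambda B)\le1/10$. Outside these two bad events every bit of $q$ is recovered.

\medskip\noindent{\em Running time:} The weights take time $O(\tau nR^3)$, which is $O(\tau n^2/\lambda)$ since $\lambda^7\le n$. For the sums, write
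\[
S(\beta,i,p)=\sum_{q\in Q_{\beta i}}\sigma(q)-\sum_{(b,h)\in[R]\times\cH}\Big(\sum_{q\in Q_{\beta i}:\,h_{qc_b}=h}\sigma(q)\Big)\cdot\big(h(p)w_b(p)\big).
\]
The second term is the product of a $BL\times RD$ matrix and an $RD\times|P|$ matrix. Both can be built in time $\tau DRn^{1+o(1)}$, which is within the bound.

Let $N=\lceil n^{7/8}\rceil$. Then $BL\ge N$ and $R\le N^{2/7}\le N^{0.29}$. The product therefore splits into $O(DBLn/N^2)$ products of shape $N\times R\times N$. Each takes $N^{2+o(1)}$ operations, for a total of $Dn^{2+o(1)}/\lambda$.
\end{proof}

We remark that the weights need only $O(\log n)$ bits. An error of $n^{-3}$ in each weight fits in the margin between $1/3$ and $1/2$. By \eqref{eq:form} and $\|A\|\le2R$, the iteration $w\leftarrow w+\frac{\lambda}{4R^2}(\one-Aw)$ shrinks the squared error by a factor $1-\frac1{4R}$. It reaches this accuracy in $O(R\log n)$ steps.

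\section{Symmetric Norms}\label{sec:symmetric}

\subsection{Preliminaries}

In this section we scale so that $r=1$, and we set $\delta=\e/10$.

\begin{definition}[Test]
A \emph{test} is a triple $(\omega,\theta,s)$ with $\omega\in[0,d]^d$, $\theta\ge0$ and $s\in[0,1]$. Its value on a vector $v$ is $g(v)=\sum_j\omega_j(|v_j|-\theta)^+$.
\end{definition}

\begin{definition}[Testable norm]\label{def:testable}
A norm with $\|v\|\ge\|v\|_\infty$ for all $v$ is \emph{$(N,K)$-testable} if we are given $N$ sets of at most $K$ tests each, with the following property. For every $e$ with $\|e\|\le1$, one of the sets satisfies:
\begin{itemize}
\item[(a)] $g(e)\le s$ for each of its tests;
\item[(b)] every $v$ with $\|v\|>1+\e/2$ has $g(v)\ge s+\delta$ for at least one of its tests.
\end{itemize}
\end{definition}

\subsection{Main Result}

\begin{theorem}\label{thm:testable}
An $(N,K)$-testable norm has a $(2+\e,\frac12)$-listing algorithm that runs in time
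\[
N\cdot(2md)^{O(m)}\cdot n^{15/8+o(1)},\qquad\text{where } m=O(\log(K\log n)).
\]
Every symmetric norm on $\R^d$ is $\big((2d)^{O(1)},O(\log2d)\big)$-testable.
\end{theorem}

The second statement is proved in Section~\ref{sec:profiles} and the first in Section~\ref{sec:walls}.

\subsection{Profiles}\label{sec:profiles}

Let $k_1=1$ and $k_{i+1}=\lfloor(1+\delta)k_i\rfloor+1$, and let $\cK$ be the set of those $k_i$ that are at most $d$. Then $|\cK|=O(\log2d)$. For every $k\in[d]$ there is $k'\in\cK$ with $k'\le k\le(1+\delta)k'$.

A \emph{profile} is a sequence $(T_k,\theta_k)_{k\in\cK}$ of the following form. The $T_k$ are nondecreasing integer powers of $1+\delta$ in $[1/d,2d]$. Each $\theta_k$ is an integer multiple of $\delta T_k/(2k)$ in $[0,T_k/k]$.

There are $O(\log2d)$ possible values of $T_k$, and hence $2^{O(\log2d)}$ nondecreasing sequences. Given $T_k$, there are $O(1)$ values of $\theta_k$. So there are $(2d)^{O(1)}$ profiles, and they can be enumerated without knowing the norm.

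\begin{lemma}\label{lem:profiles}
For every symmetric norm and every $e$ with $\|e\|\le1$, there is a profile such that:
\begin{itemize}
\item[(i)] $k\theta_k+\sum_j(|e_j|-\theta_k)^+\le T_k$ for all $k\in\cK$;
\item[(ii)] if $\tp_k(v)\le T_k$ for all $k\in\cK$, then $\|v\|\le(1+\delta)^3$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition (i) is preserved when $e$ is scaled down, so we may assume $\|e\|=1$. Let $t_k=\tp_k(e)$. Then $1/d\le t_k\le d$. Let $e^*_k$ be the $k$th largest of the numbers $|e_j|$.

Take $T_k$ to be the least power of $1+\delta$ that is at least $(1+\delta)t_k$. Take $\theta_k$ to be the least multiple of $\delta T_k/(2k)$ that is at least $e_k^*$. Then
\[
k\theta_k+\sum_j(|e_j|-\theta_k)^+\le\Big(ke_k^*+\frac{\delta T_k}2\Big)+(t_k-ke_k^*)\le\Big(\frac\delta2+\frac1{1+\delta}\Big)T_k\le T_k .
\]
This proves (i). It also shows that $\theta_k\le T_k/k$, so the sequence is a profile.

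For (ii), let $k\in[d]$ and choose $k'\in\cK$ with $k'\le k\le(1+\delta)k'$. Then
\[
\tp_k(v)\le\frac k{k'}\tp_{k'}(v)\le(1+\delta)T_{k'}\le(1+\delta)^3t_{k'}\le(1+\delta)^3t_k .
\]
Majorization gives $\|v\|\le(1+\delta)^3$.
\end{proof}

With each profile we associate one test for each $k\in\cK$. It has $\omega_j=1/T_k$ for all $j$, $\theta=\theta_k$ and $s=1-k\theta_k/T_k$. Condition (i) is exactly condition (a) of Definition~\ref{def:testable}. Suppose that $g(v)<s+\delta$ for all these tests. By \eqref{eq:hinge}, $\tp_k(v)\le(1+\delta)T_k$ for all $k\in\cK$. By (ii), $\|v\|\le(1+\delta)^4\le1+\e/2$. This gives (b), and proves the second statement of Theorem~\ref{thm:testable}.

\subsection{Wall Sampling}\label{sec:walls}

We run the following procedure for each of the $N$ sets of tests, and output the union of the lists. Put
\[
J=\lceil\log_2(100n)\rceil,\qquad m=\lceil10\delta^{-2}\ln(100KJ)\rceil .
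\]

\medskip\noindent{\em Cells:} Partition $\R^d$ by a uniformly shifted grid of side $100d$. Number the cells that contain input points, using $O(\log n)$ bits. Replace each point by its position relative to its cell, and remember the cell number. All coordinates now lie in $[0,100d)$. Differences between points of the same cell are unchanged.

\medskip\noindent{\em Walls:} For each test $(\omega,\theta,s)$ we create $J$ independent \emph{blocks}. In a block we draw independent uniform $\xi_1,\dots,\xi_d\in[0,1)$. Its \emph{walls} are the pairs $(j,z)$ with $\omega_j>0$ and $z\in(\mathbb{Z}+\xi_j)/(m\omega_j)$. Its \emph{tolerance} is $\mu=\lfloor m(s+\delta/2)\rfloor$.

A data point $p$ is \emph{left} of the wall $(j,z)$ if $p_j\le z$, and \emph{right} of it otherwise. A query $q$ is \emph{safely left} if $q_j+\theta\le z$, and \emph{safely right} if $q_j-\theta>z$. A wall \emph{misleads} $(q,p)$ if $q$ is safely on one side and $p$ is on the other. It \emph{separates} $q$ and $q'$ if they are safely on opposite sides.

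\begin{lemma}\label{lem:walls}
In a block for the test $(\omega,\theta,s)$:
\begin{itemize}
\item[(i)] if $g(p-q)\le s$, then with probability at least $1-\frac1{100KJ}$ at most $\mu$ walls mislead $(q,p)$;
\item[(ii)] if $g(\frac{q-q'}2)\ge s+\delta$, then with probability at least $\frac12$ at least $2\mu+1$ walls separate $q$ and $q'$.
\end{itemize}
\end{lemma}

\begin{proof}
In coordinate $j$, the number of walls in a half-open interval of length $\ell$ is $\lfloor m\omega_j\ell\rfloor$ or $\lceil m\omega_j\ell\rceil$, and its mean is $m\omega_j\ell$. So if we choose one interval in each coordinate, the total count is a sum of independent variables in $[0,1]$.

The misleading walls in coordinate $j$ are those in an interval of length $(|p_j-q_j|-\theta)^+$. Their total number $X$ has mean $m\,g(p-q)\le ms\le m$. As $X$ is an integer, $X>\mu$ implies $X>ms+\delta m/2$. By the Chernoff bound this has probability at most $e^{-\delta^2m/10}\le1/(100KJ)$.

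The separating walls in coordinate $j$ are those in an interval of length $(|q_j-q'_j|-2\theta)^+$. Their total number $Y$ has mean $2m\,g(\frac{q-q'}2)\ge M$, where $M=2m(s+\delta)\le2.2m$. Since $2\mu\le M-\delta m$, we get $\Pr[Y\le2\mu]\le e^{-\delta^2m/5}\le1/2$.
\end{proof}

\medskip\noindent{\em The comparison system:} Fix an order on the blocks and on the walls. We define $h_{qq'}$ by three cases.
\begin{enumerate}
\item The queries $q$ and $q'$ are in different cells. Take the first bit in which the cell numbers differ. Let $h_{qq'}(p)=1$ if the cell number of $p$ agrees with that of $q'$ in this bit, and $0$ otherwise.
\item They are in the same cell, and some block has at least $2\mu+1$ walls separating them. Take the first such block, and the first $2\mu+1$ such walls. Let $h_{qq'}(p)=1$ if $p$ is on the side of $q'$ for a majority of these walls, and $0$ otherwise.
\item In every other case let $h_{qq'}=\frac12$.
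\end{enumerate}
The choice of the bit or the walls is symmetric in $q$ and $q'$, so $h_{qq'}+h_{q'q}=1$.

A separating wall has $z\in[0,100d)$, and a block has at most $101md^3$ walls in this range. A function in case 2 is specified by a block and by $2\mu+1\le4m+1$ such walls, each with a side. Hence the system has size
\[
D\le O(\log n)+KJ\,(202md^3)^{4m+1}=(2md)^{O(m)},
\]
where we used $KJ\le e^m$. Scanning all walls in the range shows that its cost is also $(2md)^{O(m)}$. We apply Theorem~\ref{thm:core} with $\lambda=\lfloor n^{1/8}\rfloor$. This gives the running time in Theorem~\ref{thm:testable}.

\medskip\noindent{\em Correctness:} Fix a near pair $(q,p)$ in which $q$ is $(2+\e,\frac12)$-sparse. Consider the set of tests that Definition~\ref{def:testable} provides for $e=p-q$.

Since $\|p-q\|_\infty\le1$, the points $p$ and $q$ are in the same cell except with probability $1/100$. Fix a grid for which they are. Each of the following events then fails with probability at most $1/100$.
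\begin{itemize}
\item In every block at most $\mu$ walls mislead $(q,p)$. This follows from (a), Lemma~\ref{lem:walls}(i) and a union bound over at most $KJ$ blocks.
\item Every query $q'$ in the cell of $q$ with $\|q-q'\|>2+\e$ falls under case 2. Indeed, by (b) some test has $g(\frac{q-q'}2)\ge s+\delta$. By Lemma~\ref{lem:walls}(ii), all its $J$ blocks fail with probability at most $2^{-J}\le1/(100n)$.
\end{itemize}

Assume that both events hold. In case 1 we have $h_{qq'}(p)=0$, because $p$ is in the cell of $q$. In case 2, every chosen wall that has $p$ on the side of $q'$ misleads $(q,p)$. At most $\mu$ of the $2\mu+1$ walls do so, and again $h_{qq'}(p)=0$.

Thus every obstacle for $(q,p)$ lies within distance $2+\e$ of $q$. There are at most $\sqrt n\le n/(10\lambda^3)$ such queries. By Theorem~\ref{thm:core} the pair is listed with probability at least $0.97\cdot0.8>1/2$. This completes the proof of Theorem~\ref{thm:testable}. \qed

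\section{Product Spaces}\label{sec:products}

In this section every product has $d=n^{o(1)}$ factors, and distances take time $n^{o(1)}$ to compute. Time bounds are uniform over the factors.

\begin{definition}[Listable space]
Let $\kappa\ge2$ and $0<\rho\le1$. A metric space is \emph{$(\kappa,\rho)$-listable} if for every fixed $\gamma\in(0,\frac12]$ it has a $(\kappa,\gamma)$-listing algorithm that runs, for every radius, in time $n^{2-\rho\gamma+o(1)}$.
\end{definition}

Rescaling a metric does not affect this property. The real line is $(2,1)$-listable. After sorting, we find the sparse queries and report all their near pairs. The queries near a given data point are within $2r$ of each other, so each data point is reported at most $n^{1-\gamma}$ times.

\subsection{Max-Products}

\begin{lemma}\label{lem:max}
If $M_1,\dots,M_d$ are $(\kappa,\rho)$-listable, then their product with distance $\max_j\dist_j$ is $(2\kappa+2,\rho/8)$-listable.
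\end{lemma}

\begin{proof}
Run the $(\kappa,\gamma/8)$-listing algorithm in each factor. Independently, draw a set $Z$ of $\lceil n^{\gamma/8}\ln(100d)\rceil$ uniform samples from $Q$. Let $Q'$ be the set of queries $q$ such that, for every $j$, some $z_j(q)\in Z$ is within $\kappa r$ of $q$ in the factor $M_j$.

We define a comparison system on $P$ and $Q'$. For $q,q'$ at distance at most $(2\kappa+2)r$, let $h_{qq'}=\frac12$. For any other pair, with $q$ before $q'$ in a fixed order, take the first $j$ with $\dist_j(q,q')>(2\kappa+2)r$. Let $h_{qq'}(p)$ be the indicator of
\[
\dist_j(p,z_j(q'))\le(\kappa+1)r,
\]
and let $h_{q'q}=1-h_{qq'}$. By the triangle inequality, $h_{qq'}(p)=1$ if $p$ is near $q'$, and $h_{qq'}(p)=0$ if $p$ is near $q$. So all obstacles for a near pair lie within $(2\kappa+2)r$ of its query.

The system has size at most $1+2d|Z|=n^{\gamma/8+o(1)}$. Once the points $z_j(q)$ are computed, its cost is $n^{o(1)}$. We apply Theorem~\ref{thm:core} with $\lambda=\lfloor n^{\gamma/4}\rfloor$, and output the union of all the lists. The total time is $n^{2-\rho\gamma/8+o(1)}$.

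Fix a near pair $(q,p)$ in which $q$ is $(2\kappa+2,\gamma)$-sparse. With probability at least $0.99$, the set $Z$ has a point within $\kappa r$ of $q$ in every factor in which $q$ is not $(\kappa,\gamma/8)$-sparse. Assume this holds. If $q\notin Q'$, then $q$ is $(\kappa,\gamma/8)$-sparse in some factor, and that factor lists the pair with probability at least $1/2$. If $q\in Q'$, the pair has at most $n^{1-\gamma}\le n/(10\lambda^3)$ obstacles, and it is listed with probability at least $4/5$. Two independent runs bring the success probability above $1/2$.
\end{proof}

\subsection{Sum-Products}

\begin{lemma}\label{lem:sum}
If $M_1,\dots,M_d$ are $(\kappa,\rho)$-listable, then their product with distance $\sum_j\dist_j$ is $\big((2\kappa+2)(1+32/\rho),\rho/32\big)$-listable.
\end{lemma}

\begin{proof}
Scale so that $r=1$. Let $\kappa'=2\kappa+2$ and $\eta=\rho\gamma/32$, and let $\kappa''=\kappa'(1+\gamma/\eta)=\kappa'(1+32/\rho)$. In one trial we draw independent $u_1,\dots,u_d$ with $\Pr[u_j\ge t]=n^{-\eta t}$. We then run the $(\kappa',\gamma/2)$-listing algorithm of Lemma~\ref{lem:max} for the distance $\max_j\dist_j/u_j$. A pair at original distance $\Delta$ has new distance at most $t$ with probability $n^{-\eta\Delta/t}$.

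Fix a near pair $(q,p)$ in which $q$ is $(\kappa'',\gamma)$-sparse. The pair remains near with probability at least $n^{-\eta}$. A query farther than $\kappa''$ from $q$ comes within $\kappa'$ of it with probability at most $n^{-\eta-\gamma}$. So, conditioned on the pair remaining near, the expected number of such queries is at most $n^{1-\gamma}$. By Markov's inequality, with conditional probability at least $1/2$, at most $3n^{1-\gamma}\le n^{1-\gamma/2}$ queries in all are within the new distance $\kappa'$ of $q$.

A trial therefore lists the pair with probability at least $n^{-\eta}/4$. We run $\lceil4n^\eta\rceil$ trials. The time is $n^{\eta+2-\rho\gamma/16+o(1)}=n^{2-\rho\gamma/32+o(1)}$.
\end{proof}

\subsection{Symmetric Products}

\begin{theorem}\label{thm:closure}
Every symmetric product of $(\kappa,\rho)$-listable spaces is $(\kappa^*,\rho^*)$-listable, where $\kappa^*$ and $\rho^*$ depend only on $\kappa$ and $\rho$.
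\end{theorem}

\begin{proof}
We first approximate $\tp_k$ by a sum of maxima. Let $\pi\in[\frac1{4k},\frac1{2k}]$ be a power of two. Let $S\subseteq[d]$ contain each element with probability $\pi$, pairwise independently. Linear hashing gives such a distribution with support of size $O(d^2)$. Define
\[
f_k(v)=\frac k2\,\Ex\max_{j\in S}|v_j|,
\]
where an empty maximum is $0$. The maximum is at most $\tp_k(v)/k$ plus the sum of those of the $k$ largest $|v_j|$ that fall in $S$. Hence $f_k(v)\le\tp_k(v)$. Each of the $k$ largest coordinates is the only one of them in $S$ with probability at least $\pi(1-k\pi)\ge\pi/2$. Hence $f_k(v)\ge\tp_k(v)/16$.

Absorb the weights $a_j$ into the factors, and let $v(x,y)$ be the vector of factor distances. For each profile with $\delta=1/10$, consider the distance
\[
\dist'(x,y)=\max_{k\in\cK}f_k(v(x,y))/T_k .
\]
It is a maximum of sums of maxima of rescaled factor distances, with $d^{O(1)}$ terms in each. By Lemmas~\ref{lem:max} and~\ref{lem:sum} it is $(\kappa_1,\rho^*)$-listable, for constants that depend only on $\kappa$ and $\rho$. We run its algorithm for each of the $n^{o(1)}$ profiles.

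Fix a near pair $(q,p)$, and take the profile that Lemma~\ref{lem:profiles} gives for $v(q,p)/r$. By (i) and \eqref{eq:hinge}, $\dist'(q,p)\le r$. By (ii), $\dist'(q,q')\le\kappa_1r$ implies $\|v(q,q')\|\le16(1.1)^3\kappa_1r\le22\kappa_1r$. So a query that is $(22\kappa_1,\gamma)$-sparse in the product is $(\kappa_1,\gamma)$-sparse for $\dist'$. We may take $\kappa^*=22\kappa_1$.
\end{proof}

\section{Applications}\label{sec:applications}

Table~\ref{tab:sum} compares our factors for batches with the published factors achievable in truly subquadratic total time.

\begin{table}[h]
\centering
\begin{tabular}{l|c|c|c|c}
\textbf{space} & \textbf{previous} & \textbf{ref} & \textbf{here} & \textbf{Thm}\\ \hline
$\ell_p$, $2<p<\infty$ & grows with $p$ or $d$ & \cite{And09,ANNRW18,KrP26} & $3+\e$ & \ref{thm:main}\\
Orlicz, top-$k$ & $O(\log\log d)$ & \cite{ANNRW17} & $3+\e$ & \ref{thm:main}\\
any symmetric norm & $(\log\log n)^{O(1)}$ & \cite{ANNRW17} & $3+\e$ & \ref{thm:main}\\
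iterated $\ell_p$-products & $(\log\log n)^{O(1)}$ & \cite{Ind02,AIK09} & $O(1)$ & \ref{thm:products}
\end{tabular}
\caption{The first three rows assume $\log d=o(\log n/\log\log n)$; for all $d=n^{o(1)}$ our factor is $O(1)$. The last row assumes constant depth.}
\label{tab:sum}
\end{table}

\subsection{Listing to ANNS}

\begin{lemma}\label{lem:search}
Suppose that a metric space has a $(\kappa,\gamma)$-listing algorithm with running time $T$. Then batched $(\kappa+1)$-ANNS and $\kappa$-closest pair can be solved with $O((T+n^{2-\gamma})\log n)$ operations and distance computations.
\end{lemma}

\begin{proof}
Let $t=\lceil3n^\gamma\ln n\rceil$. A sample of $t$ uniform points from a set of size at most $n$ misses a fixed subset of size greater than $n^{1-\gamma}$ with probability at most $n^{-3}$. Comparing a sample with all the input points takes $O(nt)=O(n^{2-\gamma}\log n)$ distance computations.

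\medskip\noindent{\em ANNS:} Sample $t$ data points, and answer every query that is within $(\kappa+1)r$ of one of them. Let $Q'$ be the set of remaining queries. With high probability, each of them has at most $n^{1-\gamma}$ data points within distance $(\kappa+1)r$. If this is later found to fail, we stop.

Sample $t$ queries from $Q'$. For each sampled query $z$, record the data points within $(\kappa+1)r$ of it. If $q\in Q'$ is within $\kappa r$ of some sampled $z$, then the record of $z$ contains every data point near $q$. We answer $q$ by scanning one such record. The scans take $n^{2-\gamma}$ distance computations in total.

With high probability, every other query of $Q'$ is $(\kappa,\gamma)$-sparse in $Q'$. We run the listing algorithm on $P$ and $Q'$ for $O(\log n)$ independent rounds and check each listed pair. With probability $1-O(1/n)$ this finds a near point for every such query that has one.

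\medskip\noindent{\em Closest pair:} Let $Q=P$. Sample $t$ points and compare each with all the others. If two distinct points within $\kappa r$ are found, output them. With high probability this happens unless every point is $(\kappa,\gamma)$-sparse. In that case, $O(\log n)$ rounds of listing find any fixed near pair with high probability.
\end{proof}

\subsection{Deriving the Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:testable} with $N=(2d)^{O(1)}$ and $K=O(\log2d)$. Since $d\le n$, we have $m=O(\log\log n)$, and so $N(2md)^{O(m)}=n^{o(1)}d^{O(\log\log n)}$. Now apply Lemma~\ref{lem:search} with $\kappa=2+\e$ and $\gamma=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:facets}]
Rescale the coordinates so that $\max_a\omega_{aj}=1$ for every $j$. Then $\|v\|\ge\|v\|_\infty$, and the $K$ tests $(\omega_a,0,1)$ show that the norm is $(1,K)$-testable. The hypothesis gives $(2md)^{O(m)}=n^{o(1)}$. Apply Theorem~\ref{thm:testable} and Lemma~\ref{lem:search}.
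\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
The line is $(2,1)$-listable. By Theorem~\ref{thm:closure} and induction, a space of depth at most $h$ is $(\kappa_h,\rho_h)$-listable, for constants that depend only on $h$. Lemma~\ref{lem:search} with $\gamma=1/2$ gives the theorem with $C=\kappa_h+1$ and any $\alpha<\rho_h/2$.
\end{proof}

\end{document}
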